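# A quasi-polynomial χ-bound for graphs with no induced subdivision of a tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every forest $F$, graphs with no induced subdivision of $F$ and clique number $\omega\ge2$ have chromatic number at most $\omega^{O(\log\omega)}$. In particular, this holds for $P_t$-free graphs for every $t$, and for graphs excluding any fixed subdivided star. For $P_t$-free graphs with $t\ge 7$, the best previous bounds were exponential in $\omega$.

## 1. Introduction

The Erdős–Hajnal conjecture [2] says that for every graph $F$, every graph with no induced copy of $F$ has a clique or stable set of polynomial size. Huang, Ju and Zhou [5] proved it for two six-vertex graphs. One of them is the tree $E$, obtained from $P_5$ by adding a leaf at the middle vertex. The conjecture has since been proved for all paths, by Nguyen [10] and by Huang, Zhou and Zhou [7].

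For forests, much more is expected. The Gyárfás–Sumner conjecture says that if $F$ is a forest, then the chromatic number $\chi$ of an $F$-free graph is bounded by a function of its clique number $\omega$. Its polynomial version asks for $\chi\le\omega^{O(1)}$, which would imply the Erdős–Hajnal conjecture for $F$. The known bounds are far from this.

* For $P_t$-free graphs, Gyárfás [4] proved $\chi\le (t-1)^{\omega-1}$. This was improved by Gravier, Hoàng and Maffray [3] and recently by Oum [11], but all these bounds are exponential in $\omega$.
* For $P_5$-free graphs, Scott, Seymour and Spirkl [13] proved $\chi\le\omega^{\log\omega}$ when $\omega\ge3$, and Nguyen [9] proved a polynomial bound.
* For $P_6$-free graphs, Huang, Zhou and Zhou [6] recently proved $\chi\le\omega^{O(\log\omega)}$.
* For every tree $F$, Scott [12] proved that graphs with no induced subdivision of $F$ have $\chi$ bounded by a function of $\omega$. In general his function is superexponential.

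To our knowledge, no subexponential bound was known for any forest containing $P_7$. We prove a quasi-polynomial bound in the full generality of Scott's theorem. Logarithms are binary.

**Theorem 1.** *For every forest $F$ there are constants $c,m$ such that every graph $G$ with clique number $\omega\ge2$ and $\chi(G)>\omega^{c\log\omega}$ contains an induced subdivision of $F$ with at most $m$ vertices.*

If every component of $F$ has at most one vertex of degree greater than two, then every subdivision of $F$ contains $F$ as an induced subgraph. This gives the following.

**Corollary 2.** *Let $F$ be a forest whose components are paths or subdivided stars, for example $P_t$ or $E$. There is a constant $c$ such that every $F$-free graph $G$ with clique number $\omega\ge2$ satisfies*
$$\chi(G)\le\omega^{c\log\omega}\qquad\text{and hence}\qquad \alpha(G)\ge |G|/\omega^{c\log\omega}.$$

We do not obtain a polynomial bound, so these results do not imply the Erdős–Hajnal property. When the clique number is small they give more than that property does: if $\log\omega=o(\sqrt{\log|G|})$, there is a stable set of size $|G|^{1-o(1)}$.

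**Method.** The classical arguments lose at least a constant factor in $\chi$ each time they reduce $\omega$ by one. We make this loss additive, by meeting all maximum cliques with a set of small chromatic number. The obstruction to doing so is a configuration that we call a *rake*, a chromatic counterpart of the combs used in [1, 5]. Section 5 bounds the chromatic number when there is no rake. Section 6 shows that nested rakes build induced trees, so rakes can be encountered only $O(\log\omega)$ times.

We borrow several ideas. The greedy embedding in Lemma 3 goes back to Erdős and Hajnal [2]. Working with submeasures follows Liebenau, Pilipczuk, Seymour and Spirkl [8]. Trading a polynomial factor in $\chi$ for a constant factor in $\omega$ appears in [13]. Deleting the neighbourhoods of an induced path is Gyárfás's idea [4], and treating balls separately from the large-scale structure follows Scott [12]. The only external result used is the Erdős–Szekeres bound on Ramsey numbers.

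## 2. Conventions

Graphs are finite and simple. For a vertex set $X$, we write $\chi(X)$ and $\omega(X)$ for the parameters of the induced subgraph. We write $C(X)$ for the set of vertices adjacent to every vertex of $X$; thus $C(\emptyset)$ is the whole vertex set. Two sets are *anticomplete* if they are disjoint and no edge joins them. The distance between two sets is the least distance between their elements.

Fix $d\ge2$ and $H\ge1$. Let $T_h$ be the complete $d$-ary rooted tree of depth $h$, so $T_0$ is one vertex, and put $n=|T_H|$. Every forest $F$ is an induced subgraph of some such $T_H$. Every subdivision of $T_H$ then contains an induced subdivision of $F$, so it suffices to prove Theorem 1 for $F=T_H$.

Throughout, $G$ is a graph with no induced copy of $T_H$ and with clique number $\omega\ge2$. Constants depend only on $d,H$ and the parameters indicated, never on $G$ or $\omega$. Since $\omega\ge 2$, constant factors can be absorbed into $\omega^{O(1)}$.

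An *$h$-tree at $a$* is an induced subdivision of $T_h$ with root $a$. A *planted $h$-tree at $a$* is an induced subgraph formed from a subdivision of $T_h$ by attaching at its root a path, the *stem*, whose other end is $a$. The stem may have length zero. Such a tree is *in $X$* if all its vertices other than $a$ lie in $X$. We use two evident facts.

* Suppose $Q$ is an induced path from $a$ to $y$, and $X$ is anticomplete to $V(Q)\setminus\{y\}$. Then $Q$ extends any planted $h$-tree at $y$ in $X$ to a planted $h$-tree at $a$.
* Suppose $d$ planted $h$-trees at $a$ have stems of positive length and are pairwise anticomplete after deleting $a$. Then their union is an $(h+1)$-tree at $a$.

A *submeasure* on a finite set is a nonnegative, monotone, subadditive function on its subsets that vanishes on $\emptyset$. Let $\kappa$ be a submeasure on $U\subseteq V(G)$, and let $\mathcal F$ be a family of nonempty subsets of $U$. Put
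$$\tau_\kappa(\mathcal F)=\min\{\kappa(X):X\subseteq U\text{ meets every member of }\mathcal F\}.$$
This is a submeasure on families. We write $\tau$ for $\tau_\chi$.

## 3. A packing lemma

A submeasure $\kappa$ on $U\subseteq V(G)$ is *tame* if

* $\kappa(\{v\})\le1$ for all $v\in U$, and
* every $X\subseteq U$ with $\kappa(X)>1$ contains a clique $K$ with $\kappa(C(K)\cap U)\le1$.

The restriction of a tame submeasure to a subset is tame.

**Lemma 3.** *Let $\kappa$ be tame on $U$, and let $0<x\le1/(2\omega)$. Let $\mu,\nu\le\kappa$ be submeasures on $U$ with $\mu(U),\nu(U)\ge4n\omega x^{-n}$. Then there are $A,B\subseteq U$ such that*
$$\mu(A)\ge\frac{x^n}{2n}\mu(U),\qquad \nu(B)\ge x^n\nu(U),\qquad \nu(N(u)\cap B)\le x\nu(B)\ \text{ for all }u\in A.$$

*Proof.* First let $\xi\in\{\mu,\nu\}$ and $Y\subseteq U$ satisfy $\xi(Y)\ge4n\omega$. We claim that
$$\kappa\big(\{u\in U:\xi(Y\setminus N[u])\le x\xi(Y)\}\big)\le1.\tag{1}$$
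Otherwise this set contains a clique $K$ with $\kappa(C(K)\cap U)\le1$. The set $Y$ is covered by $C(K)$, by $K$, and by the sets $Y\setminus N[u]$ with $u\in K$. Hence $\xi(Y)\le1+\omega+\xi(Y)/2$, a contradiction.

Number the vertices of $T_H$ as $1,\dots,n$, with one side of its bipartition first. Put $\mu_j=\mu$ for $j$ on the first side and $\mu_j=\nu$ for $j$ on the second. Start with $V_1=\dots=V_n=U$.

For $i=1,2,\dots,n$, try to choose $v_i\in V_i$ and update each $V_j$ with $j>i$ as follows. Replace $V_j$ by $V_j\cap N(v_i)$ if $ij\in E(T_H)$, and by $V_j\setminus N[v_i]$ otherwise. We require each $V_j$ to keep more than an $x$-fraction of its $\mu_j$-value. Thus at all times $\mu_j(V_j)\ge x^n\mu_j(U)\ge4n\omega$.

Since $G$ has no induced $T_H$, the process gets stuck at some $i$. Every vertex of $V_i$ then fails the requirement for some $j>i$. By (1), the vertices that fail for a non-neighbour $j$ of $i$ have total $\mu_i$-value at most $n\le\mu_i(V_i)/2$. So for some neighbour $j>i$ of $i$, the set $A$ of vertices failing for $j$ has $\mu_i(A)\ge\mu_i(V_i)/(2n)$. Here $\mu_i=\mu$ and $\mu_j=\nu$, so we may take $B=V_j$. ∎

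**Lemma 4.** *For every $m$ there is $c$ with the following property. Let $\kappa$ be tame on $U$, and let $\mathcal F$ be a family of nonempty subsets of $U$, each of size at most $m$. If $\tau_\kappa(\mathcal F)>\omega^c$, then $\mathcal F$ has $d$ pairwise anticomplete members.*

*Proof.* We show that if $\tau_\kappa(\mathcal F)$ exceeds a sufficiently large constant power of $\omega$, then some $P\in\mathcal F$ satisfies
$$\tau_\kappa(\{P'\in\mathcal F:P'\text{ is anticomplete to }P\})\ge\omega^{-O(1)}\tau_\kappa(\mathcal F).\tag{2}$$
Applying this $d$ times proves the lemma.

List each member $P$ as $(P_1,\dots,P_m)$, repeating vertices if necessary. Index the pairs $(i,j)\in\{1,\dots,m\}^2$ by $l=1,\dots,m^2$. Choose $x_{m^2},\dots,x_1$ in this order, each a constant power of $1/\omega$, so that
$$x_l\le\frac1{2\omega}\qquad\text{and}\qquad x_l\le\frac1{4m^2}\prod_{l'>l}x_{l'}^{\,n}.$$

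Put $\mathcal A_0=\mathcal B_0=\mathcal F$. At step $l$, corresponding to $(i,j)$, consider the submeasures
$$\mu(X)=\tau_\kappa(\{P\in\mathcal A_{l-1}:P_i\in X\}),\qquad \nu(X)=\tau_\kappa(\{P\in\mathcal B_{l-1}:P_j\in X\}).$$
Both are at most $\kappa$. Apply Lemma 3 with $x=x_l$, and put
$$\mathcal A_l=\{P\in\mathcal A_{l-1}:P_i\in A\},\qquad \mathcal B_l=\{P\in\mathcal B_{l-1}:P_j\in B\}.$$
Each step loses only a factor $\omega^{O(1)}$. So if $\tau_\kappa(\mathcal F)$ is large enough, every application is valid, $\mathcal A_{m^2}\ne\emptyset$, and $\mathcal B=\mathcal B_{m^2}$ has $\tau_\kappa(\mathcal B)\ge4m$.

Take $P\in\mathcal A_{m^2}$. For the $l$th pair $(i,j)$, the family of $P'\in\mathcal B$ with $P'_j$ adjacent to $P_i$ has $\tau_\kappa$-value at most
$$x_l\tau_\kappa(\mathcal B_l)\le\tau_\kappa(\mathcal B)/(4m^2).$$
The family of members meeting $P$ has value at most $\kappa(P)\le m$. Hence the members of $\mathcal B$ anticomplete to $P$ have value at least $\tau_\kappa(\mathcal B)/2$, which proves (2). ∎

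## 4. Branching and gadgets

In this section, $J$ is any graph with clique number at most $\omega$, and distances are measured in $J$. The first lemma will be applied twice, with different meanings of "good".

**Lemma 5.** *Let $r\ge2$ and $d',m\ge1$ be integers, let $e>0$, and put $M=\omega^{d'}$. Let $a\in V(J)$, let $\mathcal K$ be a family of vertex sets, each at distance exactly $r$ from $a$, and let $\nu$ be a submeasure on $\mathcal K$. Suppose that certain pairs $(y,Y)$ are called good, and that the following hold.*

1. *Let $p$ be a vertex that is at distance less than $r$ from $a$ or lies in a member of $\mathcal K$. Then the family of members within distance $r-1$ of $p$ has $\nu$-value at most $e$.*
2. *Let $\mathcal K'\subseteq\mathcal K$ with $\nu(\mathcal K')>e$. For each $K\in\mathcal K'$, let $y_K$ be any vertex at distance $r-1$ from $a$ with a neighbour in $K$. Then there is a good pair $(y_K,Y)$ with $K\in\mathcal K'$, $Y\subseteq\bigcup\mathcal K'$ and $|Y|\le m$.*

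*If $\nu(\mathcal K)>M(M(m+r)+2)e$, then for $1\le i\le d'$ there are good pairs $(y_i,Y_i)$ with $Y_i\subseteq\bigcup\mathcal K$ and $|Y_i|\le m$, and shortest paths $Q_i$ of length $r-1$ from $a$ to $y_i$, such that the sets $L_i=(V(Q_i)\setminus\{a\})\cup Y_i$ are pairwise anticomplete.*

*Proof.* Order the neighbours of $a$. Assign each $K\in\mathcal K$ to the first neighbour $u_K$ of $a$ that is within distance $r-1$ of $K$. Fix a shortest path from $a$ through $u_K$ to $K$. Let $Q_K$ be this path without its last vertex, and let $y_K$ be the last vertex of $Q_K$.

Put $\theta=(M(m+r)+1)e$. By condition 1, the family assigned to any one neighbour has value at most $e$. We can therefore greedily choose consecutive intervals $I_1<\dots<I_M$ of the order such that the family $\mathcal K_i$ assigned to $I_i$ satisfies $\theta<\nu(\mathcal K_i)\le\theta+e$.

We construct $L_M,L_{M-1},\dots,L_1$ in this order, each of size at most $m+r$. To construct $L_i$, discard from $\mathcal K_i$ all members within distance $r-1$ of $\bigcup_{j>i}L_j$. By condition 1, the remaining family $\mathcal K_i'$ has value greater than $\theta-M(m+r)e=e$. Condition 2 gives a good pair $(y_K,Y_i)$ for $\mathcal K_i'$. Put $Q_i=Q_K$, $y_i=y_K$ and $u_i=u_K$, and define $L_i$ as in the statement.

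Let $i<j$, and suppose that $p'\in L_i$ and $p\in L_j$ are equal or adjacent. Every vertex of $L_i\setminus\{u_i\}$ is within distance $r-2$ of a member of $\mathcal K'_i$. So the discarding rule forces $p'=u_i$. Likewise, every vertex of $L_j\setminus\{u_j\}$ is within distance $r-2$ of a member of $\mathcal K_j$. No such member is within distance $r-1$ of the earlier vertex $u_i$, so $p=u_j$.

Thus the sets $L_i$ are disjoint, and the only edges between them have the form $u_iu_j$. The vertices $u_1,\dots,u_M$ contain no clique of size $\omega$, because they are all adjacent to $a$. Since $M\ge\binom{\omega+d'-2}{d'-1}$, some $d'$ of them are pairwise nonadjacent. ∎

An *$h$-gadget* in $J$ is a nonempty connected set $X$ such that, for every $y\in V(J)\setminus X$ with a neighbour in $X$, there is a planted $h$-tree at $y$ in $X$. Every single vertex is a $0$-gadget. We have the following extension property.

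> **(E)** Let $X$ be an $h$-gadget, let $X'\supseteq X$ be connected, and let $y\notin X'$ have a neighbour in $X'$. Then there is a planted $h$-tree at $y$ in $X'$. If $y$ has no neighbour in $X$, the stem can be taken to have positive length.

To see this, take a shortest path from $y$ to $X$ in $J[X'\cup\{y\}]$, and apply the definition to its penultimate vertex. In particular, $X'$ is an $h$-gadget.

**Lemma 6.** *For all $h\ge0$ and $g,r\ge1$ there are $g',c$ with the following property. Let $\mathcal X$ be a family of $h$-gadgets in $J$, each of size at most $g$, pairwise at distance at least three. If more than $\omega^c$ members are within distance $r$ of a vertex $a$, then $a$ lies in an $(h+1)$-gadget of size at most $g'$.*

*Proof.* We use induction on $r$. For $r=1$ the statement holds vacuously with $c=0$. Let $r\ge2$, and let $e$ be the power of $\omega$ given by the case $r-1$.

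Suppose some vertex $p$ within distance $r+g$ of $a$ has more than $e$ members within distance $r-1$. Then $p$ lies in an $(h+1)$-gadget of bounded size, and adding a shortest path from $a$ to $p$ finishes the proof.

Otherwise, apply Lemma 5 to the members at distance exactly $r$ from $a$, of which there are more than $\omega^c-e$. Use counting measure, $d'=2d$ and $m=g$. Call $(y,Y)$ good if $Y\in\mathcal X$ and $y$ has a neighbour in $Y$. For $c$ large enough, we obtain pairwise anticomplete connected sets $L_1,\dots,L_{2d}$ of bounded size. Each $L_i$ contains a gadget $Y_i\in\mathcal X$, and $a$ has a neighbour in $L_i$ but none in $Y_i$.

We claim that $X=\{a\}\cup L_1\cup\dots\cup L_{2d}$ is an $(h+1)$-gadget. Let $y\notin X$ have a neighbour in $X$. It has neighbours in at most one of the sets $Y_i$.

If $y$ has neighbours in at least $d+1$ of the sets $L_i$, then applying (E) to $d$ of them gives an $(h+1)$-tree at $y$. Otherwise we may assume that $y$ has no neighbour in $L_1,\dots,L_d$. By (E), these sets give an $(h+1)$-tree at $a$. A shortest path from $y$ to $a$ with interior in $L_{d+1}\cup\dots\cup L_{2d}$ serves as its stem. ∎

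Call a set *$R$-scattered* if it is a union of balls of radius at most $R$ that are pairwise at distance at least four.

**Lemma 7.** *For every $h$ there are $g,R,c$ such that the vertices of $J$ lying in no $h$-gadget of size at most $g$ can be covered by at most $\omega^c$ sets that are $R$-scattered.*

*Proof.* For $h=0$, take $g=1$. Suppose the lemma holds for $h$ with size bound $g$. Apply Lemma 6 with $r=4g+3$ to obtain $g',c'$. It remains to cover the set $U$ of vertices that lie in an $h$-gadget of size at most $g$, but in no $(h+1)$-gadget of size at most $g'$.

Choose a maximal set of points $x_i\in U$ pairwise at distance greater than $2g$. The balls of radius $2g$ around them cover $U$. For each $i$, choose an $h$-gadget of size at most $g$ containing $x_i$. These gadgets are pairwise at distance at least three.

By Lemma 6, each $x_i$ has at most $\omega^{c'}$ of the points within distance $4g+3$. So we can colour the points greedily with $\omega^{O(1)}$ colours, such that points of the same colour are at distance at least $4g+4$. The balls around the points of one colour form a $2g$-scattered set. ∎

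## 5. Graphs without rakes

Let $q\ge1$, and let $z\in\{1,2,4,\dots\}$. A *rake of order $q$ and weight $z$* is a pair $(A,B)$ of disjoint vertex sets such that:

* **(R1)** $\omega(N(b)\cap A)<2z$ for every $b\in B$;
* **(R2)** for every $X\subseteq A$ with $\chi(X)\le q$, there is a clique $K\subseteq A\setminus X$ of size $z$ with $\chi(C(K)\cap B)>q$.

**Proposition 8.** *There are constants $m_*\ge n$ and $c$ with the following property. Suppose $G$ has no $H$-tree with at most $m_*$ vertices. Let $q\ge1$ and $S\subseteq V(G)$. If $\chi/q$ is tame on $S$, and $S$ contains no rake of order $q$, then $\chi(S)\le\omega^cq$.*

*Proof.* All sets in this proof lie in $S$. Call a quantity *small* if it is at most $\omega^{O(1)}q$. The implicit constant may depend on the parameters $h,r$ below, which are ultimately bounded in terms of $d,H$.

We prove the following by induction on $h$.

> **P($h$).** There is a constant $m_h$ with the following property. Let $A,B$ be disjoint, and suppose no $a\in A$ has a planted $h$-tree in $B$ with at most $m_h$ vertices. Let $k\ge1$ with $\omega(B)\le k$, and let $\mathcal K$ be a family of $k$-cliques in $B$. Suppose that for each $K\in\mathcal K$ there is $A_K\subseteq A$ such that
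> * $|A_K|\le\omega$, and every vertex of $A_K$ has a neighbour in $K$;
> * the family of $k$-cliques in $C(A_K)\cap B$ has $\tau$-value at most $q$.
>
> Then $\tau(\mathcal K)$ is small.

For $h=0$, take $m_0=1$. Then $A=\emptyset$, so every $A_K$ is empty and $\tau(\mathcal K)\le q$. Now let $h\ge1$, assume P($h-1$), and write $m=m_{h-1}$.

**Step 1.** *Let $A,B$ be disjoint, and suppose no $a\in A$ has a planted $(h-1)$-tree in $B$ with at most $m$ vertices. Then the family of edges between $A$ and $B$ has small $\tau$-value.*

Suppose $(A,B)$ satisfies (R1) with weight $z$. Initially this holds for the largest power of two not exceeding $\omega$. Since there is no rake of order $q$, there is $X\subseteq A$ with $\chi(X)\le q$ such that every $z$-clique $K\subseteq A\setminus X$ has $\chi(C(K)\cap B)\le q$.

Let $B'$ be the set of $b\in B$ for which $N(b)\cap(A\setminus X)$ contains a $z$-clique. For any nonempty $B''\subseteq B'$, apply P($h-1$) to $(A\setminus X,B'')$ and the maximum cliques $K$ of $B''$. As $A_K$, take a $z$-clique of $A\setminus X$ in the neighbourhood of some vertex of $K$. We obtain a set of small chromatic number whose deletion reduces $\omega(B'')$. Repeating this at most $\omega$ times shows that $\chi(B')$ is small.

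Delete $X$ and $B'$. If $z\ge2$, the remaining pair satisfies (R1) with weight $z/2$. If $z=1$, no edges remain between the two sets. There are at most $1+\log\omega$ rounds, which proves Step 1.

**Step 2.** *Let $a\notin B$, and suppose there is no $h$-tree at $a$ in $B$ with at most $1+dm$ vertices. Then the family of edges between $B\cap N(a)$ and $B\setminus N(a)$ has small $\tau$-value.*

Consider the planted $(h-1)$-trees with at most $m$ vertices that are at a vertex of $B\cap N(a)$ and in $B\setminus N(a)$. No $d$ of their vertex sets are pairwise anticomplete, since together with $a$ they would form a forbidden $h$-tree. By Lemma 4 with $\kappa=\chi/q$, some set of small chromatic number meets them all. Delete this set and apply Step 1.

**Step 3.** *For every $r\ge1$ there is a constant $\ell_r$ with the following property. Let $a\notin B$ and $\omega(B)\le k$, and suppose there is no planted $h$-tree at $a$ in $B$ with at most $\ell_r$ vertices. Consider the $k$-cliques of $B$ that are not contained in $N(a)$ and are within distance $r$ of $a$ in $G[B\cup\{a\}]$. This family has small $\tau$-value.*

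For $r=1$, each such clique contains an edge between $B\cap N(a)$ and $B\setminus N(a)$. So Step 2 applies with $\ell_1=1+dm$.

For $r\ge2$, put
$$\ell_r=\max\{\ell_{r-1}+r+1,\ 1+d(m+r)\}.$$
By induction on $r$, we need only consider the family $\mathcal K$ of $k$-cliques at distance exactly $r$ from $a$. We verify the conditions of Lemma 5 in $J=G[B\cup\{a\}]$, with $\nu=\tau$, $d'=d$ and a small value of $e$. Call $(y,Y)$ good if $Y\cup\{y\}$ induces a planted $(h-1)$-tree at $y$.

*Condition 1.* The vertex $p$ is within distance $r+1$ of $a$. Let $a=p_0,p_1,\dots,p_j=p$ be a shortest path, and put
$$B_i=B\setminus\big(N[p_0]\cup\dots\cup N[p_{i-1}]\big)\qquad(0\le i\le j).$$
Then $p_i\notin B_i$. There is no planted $h$-tree at $p_i$ in $B_i$ with at most $\ell_{r-1}$ vertices, since its stem could be extended to $a$.

Let $K\in\mathcal K$ be within distance $r-1$ of $p$. Let $Y$ consist of $K$ and the interior of a shortest path from $p$ to $K$. Then $Y\subseteq B$, the set $N[p]$ meets $Y$, and every vertex of $Y$ is within distance $r-2$ of $K$ in $G[Y]$.

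Take the least $i$ such that $N[p_i]$ meets $Y$. Then $Y\subseteq B_i$, so $K$ is within distance $r-1$ of $p_i$ in $G[B_i\cup\{p_i\}]$. Moreover $K\not\subseteq N(p_i)$. For $i=0$ this holds because $r\ge2$, and for $i\ge1$ because $\omega(B)\le k$. The case $r-1$, applied to the at most $r+2$ pairs $(p_i,B_i)$, now gives condition 1.

*Condition 2.* The sets $A'=\{y_K:K\in\mathcal K'\}$ and $B'=\bigcup\mathcal K'$ are disjoint. Since $y_K\in B$, no $k$-clique of $B'$ lies in $N(y_K)$. If there is no good pair as required, then P($h-1$) applies to $(A',B')$ with $A_K=\{y_K\}$, and so $\tau(\mathcal K')$ is small.

The conclusion of Lemma 5 is impossible. Indeed, $Y_i$ is at distance at least $r$ from $a$, so it is anticomplete to $V(Q_i)\setminus\{y_i\}$. The sets $L_i$, together with $a$, would therefore form an $h$-tree at $a$ with at most $1+d(m+r)$ vertices. Hence $\tau(\mathcal K)\le M(M(m+r)+2)e$ with $M=\omega^d$, and this is small.

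**Step 4.** *P($h$) holds.*

Take $g,R$ from Lemma 7, and put
$$r=\max\{2R+2,\ g+1\},\qquad m_h=\max\{\ell_r,\ 2g+4\}.$$
Let $A,B,\mathcal K$ be as in P($h$), and let $J=G[B]$. Distances from a vertex $a\in A$ are measured in $G[B\cup\{a\}]$. All other distances are measured in $J$.

For $D\subseteq B$, let $\eta(D)$ be the $\tau$-value of the family of members of $\mathcal K$ that meet $D$. The function $\eta$ is subadditive and has two further properties.

(a) If sets $D_i$ are pairwise at distance at least four, then $\eta(\bigcup D_i)\le\max_i\eta(D_i)$. Indeed, the hitting set for $D_i$ can be chosen within distance one of $D_i$, and these hitting sets are pairwise anticomplete.

(b) Suppose that for some $K\in\mathcal K$, every vertex of $D$ is within distance $r$ of every vertex of $A_K$. Then $\eta(D)$ is small. Indeed, a clique meeting $D$ either lies in $C(A_K)$, or belongs to the family of Step 3 for one of the at most $\omega$ vertices $a\in A_K$.

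A ball of radius at most $R$ either meets no member of $\mathcal K$, or satisfies (b). By (a), every $R$-scattered set has small $\eta$-value. By Lemma 7, it remains to bound $\eta(U)$, where $U$ is the set of vertices that lie both in a member of $\mathcal K$ and in an $h$-gadget of $J$ of size at most $g$.

Join two vertices of $U$ if their distance is at most three, and let $D$ be a component of this auxiliary graph. Choose $K\in\mathcal K$ meeting $D$, and let $a\in A_K$. Some vertex of $D$ is within distance two of $a$. We claim that all vertices of $D$ are within distance $g+1$ of $a$.

If not, some $x\in D$ is at distance between $g+2$ and $g+4$ from $a$. Let $X$ be an $h$-gadget of size at most $g$ containing $x$. A shortest path from $a$ to $X$ has length between $3$ and $g+4$, so its penultimate vertex $y$ lies in $B\setminus X$. There is a planted $h$-tree at $y$ in $X$. It extends along the path to a planted $h$-tree at $a$ with at most $2g+4$ vertices, a contradiction.

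Thus (b) applies to every component $D$, and (a) shows that $\eta(U)$ is small. This proves P($h$).

**Conclusion.** Put $m_*=\max\{m_H,n\}$. Let $S'\subseteq S$ be nonempty, and let $A$ be a maximal stable subset of $S'$. Put $B=S'\setminus A$ and $k=\omega(S')$.

Every $k$-clique $K\subseteq B$ has a neighbour $y\in A$, and no $k$-clique of $B$ lies in $N(y)$. By P($H$) with $A_K=\{y\}$, a set of small chromatic number meets all $k$-cliques of $B$. Together with $A$, it meets all maximum cliques of $S'$. Starting from $S$ and repeating at most $\omega$ times shows that $\chi(S)$ is small. ∎

## 6. Proof of Theorem 1

Assume that $G$ has no $H$-tree with at most $m_*$ vertices. Let $\lambda\ge1$ be the power of $\omega$ in Proposition 8. Let $\sigma\ge1$ be the power of $\omega$ in Lemma 4 for $m=n$. Put
$$\sigma_r=(2\omega)^{H-r}\sigma\quad(0\le r\le H),\qquad t=2nH,\qquad\Lambda=2\lambda^t\sigma_0.$$
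Thus $\Lambda=\omega^{O(1)}$.

Say that $S\subseteq V(G)$ is *$(r,Z)$-supported* if there are $W\subseteq V(G)\setminus S$ and a tame submeasure $\kappa$ on $W$ such that:

* **(S1)** $\omega(N(w)\cap S)\le Z$ for every $w\in W$;
* **(S2)** every $u\in S$ is an *$r$-root over $(W,\kappa)$*. This means that for every $X\subseteq W$ with $\kappa(X)\le\sigma_r$, there is an induced copy of $T_r$ with root $u$ and all other vertices in $W\setminus X$.

Let $Z_r(S)$ be the least $Z\in\{0,2,4,8,\dots\}$ for which $S$ is $(r,Z)$-supported, and let $Z_r(S)=\infty$ if there is none. These parameters have the following properties.

* $Z_r$ does not increase when we pass to a subset.
* $Z_r$ takes only $O(\log\omega)$ values, since its finite values are at most $2\omega$.
* $Z_0(S)=0$, as witnessed by $W=\emptyset$.
* $Z_H(S)=\infty$ for nonempty $S$, since $G$ has no induced $T_H$.

**Lemma 9.** *If $\chi(S)\ge\Lambda$, then there is $S'\subseteq S$ with $\chi(S')>\chi(S)/\Lambda$ such that either $\omega(S')\le\frac34\omega(S)$, or $Z_r(S')<Z_r(S)$ for some $r$.*

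*Proof.* Suppose not. Put $s=\chi(S)/\Lambda\ge1$ and $Z_r=Z_r(S)$. In particular,
$$X\subseteq S\ \text{ and }\ \omega(X)\le\tfrac34\omega(S)\quad\Longrightarrow\quad\chi(X)\le s.\tag{3}$$
Every $X\subseteq S$ with $\chi(X)>s$ therefore contains a clique $K$ of size greater than $\omega(S)/2$. By (3) again, $\chi(C(K)\cap S)\le s$. So $\chi/q$ is tame on $S$ for every $q\ge s$.

*Extending the submeasures.* For each $r$ with $Z_r\le\omega(S)/2$, fix a witness $(W_r,\kappa_r)$ that $S$ is $(r,Z_r)$-supported. Define a submeasure on $W_r\cup S$ by
$$\kappa'_r(X)=\max\{\kappa_r(X\cap W_r),\ \chi(X\cap S)/s\}.$$
We check that it is tame. Singletons have value at most one. Suppose $\kappa'_r(X)>1$.

* If $\chi(X\cap S)>s$, choose a clique $K\subseteq X\cap S$ of size greater than $\omega(S)/2$. Then $\chi(C(K)\cap S)\le s$, and $C(K)\cap W_r=\emptyset$ by (S1).
* Otherwise $\kappa_r(X\cap W_r)>1$. Choose a clique $K\subseteq X\cap W_r$ with $\kappa_r(C(K)\cap W_r)\le1$. This clique is nonempty, so $\omega(C(K)\cap S)\le Z_r$ by (S1). Hence $\chi(C(K)\cap S)\le s$ by (3).

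*A chain of rakes.* Put $q_i=\lambda^{t-i}\sigma_0s$ for $0\le i\le t$. We construct sets $S=S_0\supseteq S_1\supseteq\dots\supseteq S_t$ with $\chi(S_i)>q_i$.

Given $S_{i-1}$, Proposition 8 provides a rake $(A_i,B_i)$ in $S_{i-1}$ of order $q_i$ and some weight $z_i$. By (R2) and (3), $z_i<\omega(S)/4$. Let $r=r_i$ be the largest index with $Z_r\le2z_i$. Then $0\le r<H$ and
$$Z_r\le2z_i<Z_{r+1}.$$
In particular $Z_r<\omega(S)/2$, so $W_r$ and $\kappa'_r$ are defined.

Let $X_i$ be the set of vertices of $A_i$ that are $(r+1)$-roots over $(W_r\cup B_i,\kappa'_r)$. By (S1) and (R1), the set $X_i$ is $(r+1,2z_i)$-supported. Thus $Z_{r+1}(X_i)<Z_{r+1}$, and our supposition gives $\chi(X_i)\le s\le q_i$.

By (R2), there is a clique $K_i\subseteq A_i\setminus X_i$ of size $z_i$ such that $S_i=C(K_i)\cap B_i$ has $\chi(S_i)>q_i$. This completes the construction.

*A contradiction.* Since $t=2nH$, some value $r$ equals $r_i$ for at least $2n$ indices $i$. Let $K$ be the union of the corresponding cliques $K_i$. By construction $K$ is a clique, $S_t\subseteq C(K)$, and
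$$|K|\ge2n\max\{1,Z_r/2\}>(n-1)Z_r.\tag{4}$$

For $v\in K$, let $\mathcal F_v$ be the family of vertex sets of induced copies of $T_r$ whose root lies in $S_t$ and whose other vertices lie in $W_r\setminus N(v)$. Any $d$ pairwise anticomplete members of $\mathcal F_v$ form, together with $v$, an induced copy of $T_{r+1}$ rooted at $v$.

Say $v\in K_i$, where $r_i=r$. All members of $\mathcal F_v$ lie in $W_r\cup B_i$. Since $v\notin X_i$, there is a set of $\kappa_r'$-value at most $\sigma_{r+1}$ such that no $d$ members avoiding it are pairwise anticomplete. Lemma 4 therefore gives
$$\tau_{\kappa'_r}(\mathcal F_v)\le\sigma_{r+1}+\sigma\le2\sigma_{r+1}.$$
Since $|K|\le\omega$, there is a set $X^*$ that meets every member of every $\mathcal F_v$ and satisfies
$$\kappa'_r(X^*)\le2\omega\sigma_{r+1}=\sigma_r.$$

Now $\chi(X^*\cap S)\le\sigma_rs\le q_t<\chi(S_t)$, so there is a vertex $u\in S_t\setminus X^*$. Also $\kappa_r(X^*\cap W_r)\le\sigma_r$. By (S2), there is an induced copy of $T_r$ with root $u$ and all other vertices in $W_r\setminus X^*$.

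This copy has at most $n-1$ non-root vertices, and by (S1) each has at most $Z_r$ neighbours in the clique $K$. By (4), some $v\in K$ is adjacent to none of them. The copy then belongs to $\mathcal F_v$ and avoids $X^*$, a contradiction. ∎

To finish, start with $S=V(G)$ and apply Lemma 9 repeatedly, as long as the current set has chromatic number at least $\Lambda$. All the sets obtained are nonempty, and none of the parameters $\omega(S),Z_0(S),\dots,Z_H(S)$ ever increases.

The clique number can fall by a factor $3/4$ only $O(\log\omega)$ times, and each $Z_r$ can decrease only $O(\log\omega)$ times. So the process stops after $O(\log\omega)$ steps, at a set with chromatic number less than $\Lambda$. Each step loses a factor of at most $\Lambda$ in chromatic number. Hence
$$\chi(G)\le\Lambda^{O(\log\omega)}=\omega^{O(\log\omega)}.$$
This proves Theorem 1 with $m=m_*$. ∎
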